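\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\e{{\bf e}}
\def\bc{{\bf c}}
\def\eps{\varepsilon}
\def\dd{\mathsf d}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\sumh}{\sideset{}{^*}\sum_{h\bmod q}}

\title{\bf An Upper Bound for Prime Palindromes\\ Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the palindromes in base $g$ have level of distribution $1/4$ for every $g\ge2$, and a level tending to the optimal value $1/2$ as $g\to\infty$. For large $g$ we also count their divisors near the square root. It follows that the number of prime palindromes up to $x$ is at most $8+o(1)$ times the expected number in every base, and at most $4-\delta+o(1)$ times the expected number in every large base, where $\delta>0$ is absolute. The latter bound is stronger than the one that the classical sieves give at level $1/2$.
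\end{abstract}

\section{Introduction}

Let $g\ge2$ be a fixed integer. A natural number with base $g$ expansion
$$
n=\sum_{k=0}^{L-1}a_kg^k,\qquad 0\le a_k<g,\quad a_{L-1}\ne0,
$$
is a {\it palindrome\/} if $a_k=a_{L-1-k}$ for all $k$. We write $\cP(x)$ for the set of palindromes up to $x$. The primes dividing $\kappa=g^3-g$ play a special role; for instance, $g+1$ divides every palindrome of even length. We therefore put
$$
\cP^*(x)=\{n\in\cP(x)\,|\,\gcd(n,\kappa)=1\}.
$$
For large $x$ both sets have order of magnitude $x^{1/2}$; see \cite[Lemma~9.1]{TP}. If the elements of $\cP^*(x)$ behaved like random integers prime to $\kappa$, the number of primes among them would be asymptotic to
$$
\mathfrak M(x)=\frac{\kappa}{\varphi(\kappa)}\cdot\frac{\#\cP^*(x)}{\log x}.
$$
Our subject is the quantity
$$
C_g=\limsup_{x\to\infty}\frac{\#\{n\in\cP(x)\,|\,n\text{ is prime}\}}{\mathfrak M(x)}.
$$

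Banks, Hart and Sakata~\cite{BHS} proved that the proportion of primes in $\cP(x)$ is $O(\log\log\log x/\log\log x)$. Col~\cite{Col} showed that the palindromes have a positive level of distribution, and hence that $C_g<\infty$. Tuxanidy and Panario~\cite{TP} obtained the level $1/5$; see~\cite{JK,Tu} for later work on square-free palindromes. A level $\theta$ gives $C_g\le2/\theta$ by Selberg's sieve or the linear sieve, so the best bound available from the literature is, to our knowledge, $C_g\le10$. As there are only $O(x^{1/2})$ palindromes up to $x$, the level cannot exceed $1/2$, and this argument cannot give a constant below $4$.

In this paper, we first obtain the level of distribution
$$
\theta_g\ge\max\left\{\frac14,\ \frac12-O\left(\frac{\log\log 3g}{\log g}\right)\right\};
$$
see Theorem~\ref{thm:BV}. For large $g$ we then cross the square root, by counting the divisors of palindromes that have size up to $x^{1/2+\eps}$ with a smooth weight; see Theorem~\ref{thm:middle}. One consequence is an asymptotic formula for the divisor function over palindromes (Corollary~\ref{cor:tau}). Another is our main result, Theorem~\ref{thm:main}: {\it there are absolute constants $\delta>0$ and $g_0$ such that}
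$$
C_g\le8\quad\text{for all }g\ge2,\qquad\qquad C_g\le4-\delta\quad\text{for all }g\ge g_0.
$$
We have not computed $\delta$ or $g_0$, and we obtain no lower bound for the number of prime palindromes.

The proof of Theorem~\ref{thm:BV} builds on Col's pointwise bound for exponential sums and on the mean square estimate of~\cite{TP}. For Theorem~\ref{thm:middle}, we use the fact that the frequencies at which these sums are large form a self-similar set in $\R\times\prod_{p\mid g}\Q_p$. This leads to a random walk on an $S$-arithmetic homogeneous space, as in work of Khalil and Luethi~\cite{KL}. We prove that the walk equidistributes by the multislicing strategy of B\'enard and He~\cite{BH} and of B\'enard, He and Zhang~\cite{BHZ}. In place of Bourgain's projection theorem~\cite{Bo}, we need one for the above ring with exponents independent of $g$. Its proof follows the sum-product pattern of~\cite{Bo,KT}; the additional input is that a sum of squares can vanish $p$-adically without being small in $\R$. Finally, we show that Selberg's bound can be nearly attained only if many palindromes without small prime factors have a divisor very close to their square root, which Theorem~\ref{thm:middle} forbids. This last step is in the spirit of Chen's double sieve~\cite{Ch}.

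We write $\e(\alpha)=\exp(2\pi i\alpha)$, $\|\alpha\|$ for the distance from $\alpha$ to $\Z$, and $\tau$ for the divisor function. A star restricts a sum to reduced residues. Unless we say otherwise, implied constants, and small positive constants denoted by $c$, may depend on $g$ and on any parameters declared to be fixed.

\section{Preliminary Estimates}

Let $\Z_g=\prod_{p\mid g}\Z_p$, $\Q_g=\prod_{p\mid g}\Q_p$ and $K=\R\times\Q_g$, with $\Q$ embedded diagonally. For $z=(z_\infty,z_g)\in K$, let $|z|$ be the larger of $|z_\infty|$ and $\inf\{g^{-v}\,|\,z_g\in g^v\Z_g\}$. Put $t=(g^{-1},g)$, so that $|tz|=|z|/g$, and let
$$
\Gamma_n=\Big\{\sum_{i=0}^{n-1}c_it^i\ \Big|\ c_i\in\{0,1,\ldots,g-1\}\Big\}.
$$
The $g$-adic parts of these $g^n$ points are the integers in $[0,g^n)$, and their real parts are the multiples of $g^{1-n}$ in $[0,g)$. The {\it height\/} of a unit $z\in K^\times$ is
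$$
\hgt(z)=\big|\log_g|z_\infty|\big|+\sum_{p\mid g}\big|\log_g|z_g|_p\big|.
$$

In this section, ``bounded'' means bounded in terms of $g$, the integer $n$ is large in terms of $g$, and $\Delta,\Theta\ge\sqrt n$. {\it The constants in $O(\Delta)$, $O(\Theta)$, $\ll\Delta$ and $\ll\Theta$ are absolute.} These terms absorb errors of size $O_g(\log n)$.

All random variables take finitely many values, and $H$ and $I$ denote entropy and mutual information to the base $g$. For $z\in K$ let
$$
[z]=\big(\lfloor g^nz_\infty\rfloor,\ z_g\bmod g^n\Z_g\big)\in\Z\times(\Q_g/g^n\Z_g).
$$
If $Z$ is $K$-valued, we write $H[Z]=H([Z])$ and $H[Z|C]=H([Z]\,|\,C)$, and we write $H[Z_\infty]$, $H[Z_g]$ for the entropies of the two components of $[Z]$. Tuples and polynomials are rounded coefficientwise. Multiplication by $z^{\pm1}$ maps a fibre of $[\,\cdot\,]$ into $O(g^{\hgt(z)})$ fibres, so
\begin{equation}\label{eq:dilate}
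\big|H[zZ]-H[Z]\big|\le\hgt(z)+O(1),
\end{equation}
and similarly for each component. We often use this without comment.

The {\it Ruzsa distance\/} is $\dd(Y,Z)=H[Y'-Z']-\frac12H[Y]-\frac12H[Z]$, where $Y',Z'$ are independent copies of $Y,Z$. We need the following standard inequalities for random variables in an abelian group; see \cite{Tao} and \cite[Appendix~A]{GGMT}. As $[y\pm z]-([y]\pm[z])$ takes only two values, they hold in our setting with an additive error $O(1)$. The distance $\dd$ is symmetric and satisfies the triangle inequality, and
\begin{align}
&\big|H[Y]-H[Z]\big|\le2\dd(Y,Z),\qquad \dd(Y,-Z)\le3\dd(Y,Z),\label{eq:R1}\\
&H[Y-Y']+H[Z]\le H[Y-Z]+H[Y'-Z]\quad\text{if $Z$ is independent of $(Y,Y')$},\label{eq:R2}\\
&H[Z+Y+Y']+H[Z]\le H[Z+Y]+H[Z+Y']\quad\text{if $Y,Y',Z$ are independent}.\label{eq:R3}
\end{align}
The entropic Balog--Szemer\'edi--Gowers lemma states that for any pair $(Y,Z)$, with $S=[Y]+[Z]$, the conditioned variables satisfy
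\begin{equation}\label{eq:BSG}
\E\,\dd\big((Y|S),(Z|S)\big)\le3I([Y];[Z])+2H(S)-H[Y]-H[Z].
\end{equation}
Finally, since conditioning does not increase entropy,
\begin{equation}\label{eq:cond}
\E\,\dd\big(Y,(Y|C)\big)\le\dd(Y,Y)+\tfrac12I([Y];C).
\end{equation}

\begin{lem}\label{lem:squares}
Let $\Theta\le n/20$, and let $\cR\subset\R\times\Z_g$ be a set of at least $g^{n-\Theta}$ points whose $g$-adic parts are distinct modulo $g^n$ and whose real parts are at least $g^{-n}$ apart. Then there are $\lambda_i,\lambda_i'\in\cR$ such that $\mu=\sum_{i=0}^{40}(\lambda_i-\lambda_i')^2$ satisfies
$$
\mu_g\in g^n\Z_g\qquad\text{and}\qquad\mu_\infty\ge\tfrac14g^{-20\Theta}.
$$
\end{lem}

\begin{proof}
Among the sets $\cR'=\{\lambda\in\cR\,|\,\lambda_g\equiv a\bmod q\}$ with $q\mid g^n$, choose one that maximizes $q^{9/10}\#\cR'$. Then $g^{n-\Theta}q^{-9/10}\le\#\cR'\le g^n/q$. Hence $q\le g^{10\Theta}$ and $\#\cR'\ge g^{n-10\Theta}$, and there are $\lambda_0,\lambda_0'\in\cR'$ whose real parts differ by at least $\frac12g^{-10\Theta}$.

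Let $z,z'$ be independent copies of $(\lambda_g-a)/q$, where $\lambda$ is uniform on $\cR'$. If $r\mid g^n/q$, then by maximality $z$ lies in any given class modulo $r$ with probability at most $r^{-9/10}$. For $\gcd(h,r)=1$, the matrix $(\e(-2huv/r))_{u,v\bmod r}$ has operator norm $(r\gcd(2,r))^{1/2}$. Therefore
$$
\big|\E\,\e\big(h(z-z')^2/r\big)\big|\le(r\gcd(2,r))^{1/2}r^{-9/10}\le r^{-1/10}\qquad(r\ge3).
$$
For $r=2$ the left side is at most $(2^{1/10}-1)^2$, so the last bound still holds. Since $\sum_{r\ge2}\varphi(r)r^{-4}<1$, Fourier inversion shows that a sum of $40$ independent copies of $(z-z')^2$ takes every value modulo $g^n/q$. We can thus choose the remaining $\lambda_i,\lambda_i'$ in $\cR'$ so that $\mu_g/q^2\equiv0\pmod{g^n/q}$.
\end{proof}

\begin{lem}\label{lem:sumprod}
Let $A$ and $W$ be $K$-valued random variables, with $W$ bounded. Let $\gamma_1,\gamma_2\in K$, and let $\cG$ consist of at least $g^{n-\Theta}$ points of a translate of $\Gamma_n$. Suppose that for every $\gamma\in\cG$ the elements $\gamma_1-\gamma_2$, $\gamma-\gamma_1$, $\gamma-\gamma_2$ are units of height at most $\Theta$, and that
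$$
\dd\big(A,\lambda(\gamma)W\big)\le\Theta,\qquad\text{where}\quad\lambda(\gamma)=\frac{\gamma_1-\gamma}{\gamma-\gamma_2}.
$$
Then $H[W]\ge H[W_\infty]+H[W_g]-O(\Theta)$.
\end{lem}

\begin{proof}
We may assume that $\Theta/n$ is less than a small absolute constant, since the assertion is otherwise trivial. The denominator of $\lambda(\gamma)_g$ is an integer $\rho\le g^{2\Theta}$. Passing to a subset of $\cG$ of size at least $g^{n-3\Theta}$, we may suppose that it does not depend on $\gamma$. The points $\tilde\lambda(\gamma)=(1,\rho)\lambda(\gamma)$ lie in $\R\times\Z_g$, and
$$
\tilde\lambda(\gamma)-\tilde\lambda(\gamma')=\frac{(1,\rho)(\gamma_2-\gamma_1)}{(\gamma-\gamma_2)(\gamma'-\gamma_2)}\,(\gamma-\gamma'),
$$
where the fraction has height at most $5\Theta$. So for each $\gamma$ there are only $g^{O(\Theta)}$ points $\gamma'$ for which this difference has real part in $(-g^{-n},g^{-n})$ or $g$-adic part in $g^n\Z_g$. A greedy selection gives a set $\cR$ of $g^{n-O(\Theta)}$ points $\tilde\lambda(\gamma)$ to which Lemma~\ref{lem:squares} applies. Let $\mu$ be the element it provides.

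For $\lambda,\lambda'\in\cR$ we have $\dd(\lambda W,\lambda'W)\ll\Theta$. Fix $\lambda_*\in\cR$, and let $Z$ be an independent copy of $\lambda_*^2W$. Comparing both $\lambda\lambda'W$ and $Z$ with $\lambda\lambda_*W$, and using \eqref{eq:dilate} and~\eqref{eq:R1}, we see that $\dd(Z,\pm\lambda\lambda'W)\ll\Theta$. Put $\mathcal N(Y)=H[Z+Y]-H[Z]$, where $Y$ is taken to be independent of $Z$. Then $\mathcal N(\pm\lambda\lambda'W)\ll\Theta$, and in particular $\mathcal N(\pm Z)\ll\Theta$.

Let $Y,Y'$ be arbitrary, possibly dependent, and let $Z',Z''$ be further independent copies of $Z$. By \eqref{eq:R2} and~\eqref{eq:R3}, up to $O(1)$ we have
\begin{align*}
H[Z+Y+Y']&\le H[(Z+Y)+(Z'+Y')]\\
&\le H[Z+Y-Z'']+H[Z'+Y'+Z'']-H[Z]\\
&\le H[Z]+\mathcal N(Y)+\mathcal N(Y')+\mathcal N(-Z)+\mathcal N(Z).
\end{align*}
Thus $\mathcal N(Y+Y')\le\mathcal N(Y)+\mathcal N(Y')+O(\Theta)$. As $\mu W$ is a sum of $164$ terms $\pm\lambda\lambda'W$, it follows that $H[Z+\mu W]\le H[W]+O(\Theta)$.

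On the other hand, $(\mu W)_g$ takes $O(1)$ values modulo $g^n\Z_g$, and $\mu_\infty\ge g^{-O(\Theta)}$. Hence
$$
H[Z+\mu W]\ge H[Z_g]+H[(Z+\mu W)_\infty\,|\,Z]-O(1)\ge H[W_g]+H[W_\infty]-O(\Theta).\qedhere
$$
\end{proof}

\begin{prop}\label{prop:proj}
There is an absolute constant $0<c_0<1/3$ with the following property. Let $P\in K[T]$ be a random polynomial of degree at most $2$ with bounded coefficients, let $C$ be a random variable, and let $\gamma$ be a random point of $\Gamma_n$ with $H(\gamma|P,C)\ge n-\Delta$. Write $H[P|C]=3\sigma$. Then
\begin{equation}\label{eq:rank2}
H[P(\gamma),P'(\gamma)\,|\,C,\gamma]\ge2\sigma-O(\Delta).
\end{equation}
If moreover $H[P(\gamma)_\infty|C,\gamma]$ and $H[P(\gamma)_g|C,\gamma]$ are both at least $n-\Delta$, then
\begin{equation}\label{eq:rank1}
H[P(\gamma)\,|\,C,\gamma]\ge\sigma+c_0(6n-3\sigma)-O(\Delta).
\end{equation}
\end{prop}

\begin{proof}
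Take four copies of $\gamma$ that are independent given $(P,C)$, and let $\gamma_i$ be the $i$-th copy plus $it^{n+2}$. The shift changes the entropies in the statement by $O(1)$, and it makes each difference $z=\gamma_i-\gamma_k$, $i\ne k$, a unit. With $C'=(C,\gamma_1,\ldots,\gamma_4)$ we have $H[P|C']\ge3\sigma-4\Delta$.

The pair $(\gamma_i,\gamma_k)$ has entropy at least $2n-2\Delta$. By Jensen's inequality, any positive function $\Psi$ of this pair therefore satisfies $\E\log_g\Psi\le2\Delta+\log_g\overline\Psi$, where $\overline\Psi$ is the mean of $\Psi$ over all $g^{2n}$ pairs. For $\Psi=1/|z_\infty|$ this mean is $O(n)$. For $\Psi=\prod_{p\mid g}|z_g|_p^{-1}$ it is at most $\sum_qq(1/q+g^{-n})\le n^{O(1)}$, where $q\le4g^{n+2}$ runs over integers composed of primes dividing $g$. Consequently,
\begin{equation}\label{eq:hts}
\E\hgt(\gamma_i-\gamma_k)\ll\Delta.
\end{equation}

Put $b_{ik}=2P(\gamma_i)+(\gamma_k-\gamma_i)P'(\gamma_i)$, and note that $b_{ik}=b_{ki}$. The linear map $P\mapsto(b_{12},b_{13},b_{23})$ has determinant $\pm4\prod_{i<k\le3}(\gamma_i-\gamma_k)$. By Cramer's rule and~\eqref{eq:hts}, $H[b_{12},b_{13},b_{23}|C']\ge3\sigma-O(\Delta)$. By submodularity, twice this entropy is at most the sum of the entropies of the three pairs. Each pair is a bounded linear function of some $(P(\gamma_i),P'(\gamma_i))$, and \eqref{eq:rank2} follows.

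Now put $s_i=P(\gamma_i)$. In the same way, any three of $[s_1],\ldots,[s_4]$ have joint entropy at least $3\sigma-O(\Delta)$ given $C'$. In particular, $H[P(\gamma)|C,\gamma]\ge\sigma-O(\Delta)$. To prove~\eqref{eq:rank1} it is therefore enough to show that
\begin{equation}\label{eq:goal}
\sigma\ge2n-O(\Theta),\qquad\text{where}\quad\Theta=\Delta+\max\big\{0,\ H[P(\gamma)|C,\gamma]-\sigma\big\}.
\end{equation}
For distinct $i,j,k$ we have
\begin{equation}\label{eq:indep}
\sigma-O(\Theta)\le H\big[s_i\,\big|\,C',[s_j],[s_k]\big]\le H[s_i|C,\gamma_i]\le\sigma+O(\Theta).
\end{equation}
Let $A$ and $B$ be the values at $\gamma_1$ and $\gamma_2$ of the linear polynomial $(P(T)-s_3)/(T-\gamma_3)$. They are bounded, and with $\lambda=\lambda(\gamma_4)$ as in Lemma~\ref{lem:sumprod},
$$
A=\frac{s_1-s_3}{\gamma_1-\gamma_3},\qquad B=\frac{s_2-s_3}{\gamma_2-\gamma_3},\qquad
A+\lambda B=\frac{(\gamma_1-\gamma_2)(s_4-s_3)}{(\gamma_4-\gamma_2)(\gamma_4-\gamma_3)}.
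$$
Put $\cC=(C,\gamma_1,\gamma_2,\gamma_3,[s_3])$ and $\omega=(\cC,\gamma_4,[A]+[\lambda B])$. Write $A_\omega,B_\omega$ for $A,B$ conditioned on $\omega$. By \eqref{eq:hts} and~\eqref{eq:indep}, each of $H[A|\cC]$, $H[B|\cC]$, $H[A|\omega]$, $H[B|\omega]$ equals $\sigma+O(\Theta)$. Also $I([s_2];\omega\,|\,C,\gamma_2)\ll\Theta$, so our hypothesis on the components of $P(\gamma)$ gives
\begin{equation}\label{eq:marg}
H[B_\infty|\omega]\ge n-O(\Theta),\qquad H[B_g|\omega]\ge n-O(\Theta).
\end{equation}
Applying \eqref{eq:BSG} to $(A,\lambda B)$ conditionally on $(\cC,\gamma_4)$, and using \eqref{eq:indep} again, we obtain
\begin{equation}\label{eq:afterBSG}
\E\,\dd(A_\omega,\lambda B_\omega)\ll\Theta,\qquad\text{and so}\qquad
\E\,\dd(A_\omega,A_\omega)+\E\,\dd(B_\omega,B_\omega)\ll\Theta.
\end{equation}

We next separate the conditioning from $\lambda$. Given $\omega$, let $\tilde A,\tilde B$ be independent copies of $A_\omega,B_\omega$, and put $V=([\tilde A],[\tilde B])$. Then $H(V|\omega)\ge2\sigma-O(\Theta)$ and $H(V|\cC)\le2\sigma+O(\Theta)$, so $I(V;\omega|\cC)\ll\Theta$. Let $\omega'$ be a conditionally independent copy of $\omega$ given $(\cC,V)$. Then
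$$
I(V;\omega,\omega'|\cC)\le2I(V;\omega|\cC)\ll\Theta,\qquad I(\omega;\omega'|\cC)\le I(V;\omega|\cC)\ll\Theta.
$$
By the first estimate, \eqref{eq:cond} and~\eqref{eq:afterBSG}, both $A_\omega$ and $A_{\omega'}$ are at mean distance $O(\Theta)$ from $(\tilde A|\omega,\omega')$, and hence from each other. The same holds for $B_\omega$ and $B_{\omega'}$. Using \eqref{eq:afterBSG}, the second estimate, and the bound $H(\gamma_4|\cC)\ge n-\Delta$, we conclude that
$$
\E\,\dd\big(A_{\omega'},\lambda(\gamma_4)B_{\omega'}\big)\ll\Theta,\qquad H(\gamma_4|\omega')\ge n-O(\Theta).
$$

Let $\Xi$ be the sum of $|\dd(A_{\omega'},\lambda(\gamma_4)B_{\omega'})|$ and the heights of $\gamma_1-\gamma_2$, $\gamma_4-\gamma_1$, $\gamma_4-\gamma_2$. A value $o$ of $\omega'$ determines $\gamma_1$ and $\gamma_2$. Put
$$
\Theta_o=\Delta+n-H(\gamma_4|\omega'=o)+\E(\Xi\,|\,\omega'=o),
$$
which has mean $O(\Theta)$. Given $\omega'=o$, the set $\cG$ of values of $\gamma_4$ with $\Xi\le2\Theta_o$ has probability at least $1/2$, so $\#\cG\ge g^{n-2\Theta_o-2}$. Lemma~\ref{lem:sumprod} yields
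$$
H[B_o]\ge H[(B_o)_\infty]+H[(B_o)_g]-O(\Theta_o).
$$
Averaging over $o$ and using~\eqref{eq:marg}, we obtain~\eqref{eq:goal}.
\end{proof}

\section{Distribution of Lattices}

Let $\cL={\rm SL}_2(\R)/{\rm SL}_2(\Z)$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure. For smooth $f$ on $\cL$, let $\|f\|$ be the largest supremum of a derivative of $f$ of order between $0$ and $3$, with respect to a fixed basis of the Lie algebra. Write
$$
u(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad a(z)=\begin{pmatrix}z&0\\0&1\end{pmatrix}.
$$
We use the mixing of the horocycle flow~\cite{Ra}. As ${\rm SL}_2(\Z)$ has no exceptional eigenvalues, for $f_1$ of mean zero we have
\begin{equation}\label{eq:mix}
|\langle f_1\circ u(z),f_2\rangle|\ll(1+|z|)^{-1/2}\|f_1\|\,\|f_2\|\qquad(z\in\R).
\end{equation}

Let $G={\rm PGL}_2(K)$ and $U={\rm PGL}_2(\Z_g)$, and let $\Lambda$ be the image of ${\rm GL}_2(\Z[1/g])$, which is a lattice in $G$. For $h\in G$, let $\pi(h\Lambda)\in\cL$ be the lattice
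$$
h_\infty\{v\in\Z[1/g]^2\,|\,h_gv\in\Z_g^2\},
$$
rescaled to have covolume one. The map $\pi$ commutes with ${\rm PGL}_2(\R)$, identifies $U\backslash G/\Lambda$ with $\cL$, and preserves the invariant probability measures. If $j\ge0$, and $\zeta\in K$ has $\zeta_g\in\Z$, then
\begin{equation}\label{eq:lattice}
\pi\big(a(t^{-j})u(\zeta)\Lambda\big)=\big\{(r+q\zeta_\infty,\ qg^{-j})\ \big|\ q,r\in\Z,\ r+q\zeta_g\equiv0\bmod g^j\big\}.
\end{equation}

Give $G$ a right-invariant metric in which $I+E$ is at distance $\asymp\max|E_{ik}|$ from the identity when $E$ is small and $E_{22}=0$. Give $G/\Lambda$ the quotient metric. A ball of radius $\rho<1$ in $G$ has measure $\asymp\rho^6$. If $\pi(y)$ has no nonzero vector shorter than $\eta\le1$, then $y=h\Lambda$ with $h_g\in U$ and with $h_\infty$ of determinant $\pm1$ and norm $O(1/\eta)$. So the map $h'\mapsto h'y$ is injective on a ball of radius $\gg\eta^2$ about the identity. For each $M\ge0$, fix a maximal $g^{-M}$-separated subset of $G/\Lambda$, and let $C_M(y)$ be a point of it nearest to $y$. The function $C_M$ takes $O(1)$ values on any ball of radius $O(g^{-M})$.

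Now let $X=g^N$ and $\alpha\in\R$, and let $d$ be a positive integer with $g/d\in\Z_g$. For digit strings $\bc,\bc'\in\{0,\ldots,g-1\}^N$, indexed from $0$, and for $0\le j\le N$, define
$$
y_j=a(t^{-j})\,u\Big(\sum_{i<j}c_it^i+\sum_{i<N}c_i'\,t^i\Big)\,a(1/d)\,u\big((X\alpha,0)\big)\Lambda.
$$
Thus $y_{j+n}=a(t^{-n})u(\gamma)y_j$, where $\gamma=\sum_{i<n}c_{j+i}t^i\in\Gamma_n$.

\begin{lem}\label{lem:cusp}
The proportion of pairs $(\bc,\bc')$ for which $\pi(y_j)$ has a nonzero vector shorter than $\eta$ is $O(Nd\eta)$.
\end{lem}

\begin{proof}
We may assume that $d\eta$ is small in terms of $g$. Fix $\bc'$. For the pairs in question, $\pi(a(d)y_j)$ has a nonzero vector of length at most $\eta'$, where $\eta'\asymp d^{1/2}\eta$. This lattice has the form~\eqref{eq:lattice} with $\zeta=d\gamma+\beta$, where $\gamma=\sum_{i<j}c_it^i$ and $\beta$ is fixed. The short vector has $q\ne0$, so we may suppose that $Q\le q<2Q$, where $Q\le\eta'g^j$ is one of $O(N)$ powers of two.

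Fix $Q$, and let $k$ be least with $g^k\ge10gd^{1/2}Q$; then $k\le j$. Suppose that $\gamma,\tilde\gamma$ have the same first $k$ digits and give short vectors with parameters $(q,r)$, $(\tilde q,\tilde r)$. Then $g^k$ divides $\tilde qr-q\tilde r$, while
$$
|\tilde qr-q\tilde r|\le4Q\eta'+4Q^2dg^{1-k}<g^k.
$$
Hence $r/q=\tilde r/\tilde q$, and $|\gamma_\infty-\tilde\gamma_\infty|\le2\eta'/(dQ)$. Among the $\gamma$ with given first $k$ digits, the proportion that occur is therefore $\ll g^k\eta'/(dQ)+g^{k-j}\ll d\eta$.
\end{proof}

\begin{lem}\label{lem:step}
Let $n$ be large in terms of $g$, let $\Delta\ge\sqrt n$, and let $0\le j\le N-5n$. Let $(\bc,\bc')$ be uniformly distributed on a set of at least $g^{2N-\Delta}$ pairs, for none of which $\pi(y_j)$ has a nonzero vector shorter than $g^{-n}$. Put $\cD_i(M)=6M-H(C_M(y_i))$. Then, with an absolute implied constant,
$$
\cD_{j+n}(4n)\le\tfrac13\cD_j(3n)+\big(\tfrac13+c_0\big)\cD_j(4n)+\big(\tfrac13-c_0\big)\cD_j(5n)+O(\Delta).
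$$
\end{lem}

\begin{proof}
Write $y=y_j$, $C_M=C_M(y)$, $H_M=H(C_M)$, and $y_{j+n}=a(t^{-n})u(\gamma)y$. Any $n$ of the $2N$ digits have entropy at least $n-\Delta$ given all the others. In particular, $H(\gamma|y)\ge n-\Delta$.

For $M\in\{3n,4n\}$ write $y=(I+t^MV)C_M$, where $V$ is a bounded matrix depending on $y$ and $M$, and put
$$
P_M(T)=V_{12}+(V_{22}-V_{11})T-V_{21}T^2.
$$
This polynomial determines $V$ modulo scalar matrices. The upper right entry of $u(T)Vu(-T)$ is $P_M(T)$, and the difference of its diagonal entries is $\pm P_M'(T)$. Suppose that $y$ and $\tilde y=(I+E)y$ are two values of $y_j$ with the same $C_M$, and that $E=O(g^{-3n})$. By injectivity, $I+E$ and $(I+t^M\tilde V)(I+t^MV)^{-1}$ are equal in $G$, so
\begin{equation}\label{eq:linear}
E=t^M(\tilde V-V)+\text{a scalar matrix}+O(g^{-6n}).
\end{equation}
It follows that, given $C_M$, each of $[P_M]$ and $C_{M+n}$ determines the other up to $O(1)$ possibilities. Hence
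\begin{equation}\label{eq:increment}
H[P_M|C_M]=H_{M+n}-H_M+O(1).
\end{equation}

Let $Z=C_{4n}(y_{j+n})$. If $y,\tilde y$ occur with the same values of $\gamma$ and $Z$, then $\tilde y=(I+E)y$ with
$$
u(\gamma)Eu(-\gamma)=\begin{pmatrix}O(g^{-4n})&O(g^{-5n})\\O(g^{-3n})&O(g^{-4n})\end{pmatrix}.
$$
By~\eqref{eq:linear}, up to $O(1)$ possibilities, $(Z,\gamma)$ determines the triple
$$
Z_1=\big(C_{3n},[P_{3n}(\gamma)],[P_{3n}'(\gamma)]\big),
$$
and $(Z,\gamma,C_{4n})$ determines $[P_{4n}(\gamma)]$. In the same sense, $(C_{4n},\gamma)$ also determines $Z_1$. Therefore
\begin{align}
H(Z)&\ge H(Z_1|\gamma)+H(Z|Z_1,\gamma)-O(1)\ge H(Z_1|\gamma)+H(Z|C_{4n},\gamma)-O(1)\notag\\
&\ge H_{3n}+H[P_{3n}(\gamma),P_{3n}'(\gamma)|C_{3n},\gamma]+H[P_{4n}(\gamma)|C_{4n},\gamma]-O(\Delta).\label{eq:slices}
\end{align}

We now check the extra hypothesis of Proposition~\ref{prop:proj} for $P_{4n}$. Put $\gamma'=\sum_{i<n}c'_{j+4n+i}t^i$, and condition on all other digits. This fixes $\gamma$, and $y=u(t^{4n}\gamma')y^0$ with $y^0$ fixed. So $C_{4n}$ takes $O(1)$ values, and for each of them \eqref{eq:linear} shows that $P_{4n}(\gamma)-\gamma'$ is constant up to $O(g^{-2n})$. Either component of $[P_{4n}(\gamma)]$ thus determines $\gamma'$ up to $O(1)$ possibilities. Hence each has entropy at least $n-2\Delta$ given $(C_{4n},\gamma)$.

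Inserting \eqref{eq:rank2}, \eqref{eq:rank1} and~\eqref{eq:increment} into~\eqref{eq:slices}, we find that
$$
H(Z)\ge\tfrac13(H_{3n}+H_{4n}+H_{5n})+c_0(6n-H_{5n}+H_{4n})-O(\Delta),
$$
which is the stated inequality.
\end{proof}

For $\alpha\in\R$ and $\bc\in\Z^N$, put
$$
L(\alpha)=\big\{\big(X(h+q\alpha),\ q/X\big)\ \big|\ h,q\in\Z\big\},\qquad
\xi(\bc)=\frac1X\sum_{i=0}^{N-1}c_i(g^{-i}-g^i).
$$

\begin{thm}\label{thm:lattices}
There is an absolute constant $\eps_0>0$ such that the following holds for every $g\ge2$. Let $d\le X^{\eps_0}$ be a positive integer with $g/d\in\Z_g$, let $\chi$ be a unitary character of $\Z^N$, and let $f$ be a smooth function on $\cL$ of mean zero. Then, uniformly in $\alpha$, $d$ and $\chi$,
$$
\frac1{X^2}\sum_{\bc,\bc'\in\{0,\ldots,g-1\}^N}\chi(\bc+\bc')\,f\big(L(\alpha+d\,\xi(\bc+\bc'))\big)\ll X^{-\eps_0}\|f\|.
$$
\end{thm}

\begin{proof}
Assume that $\|f\|=1$ and that $N$ is large, and write $\eps=\eps_0$. Fix an absolute integer $r$ with $6(1-c_0/4)^r\le1/4$. Let $m$ be the largest multiple of $4^r$ not exceeding $2^{-r}N$, and put $n_0=4^{-r}m$. We take $\eps$ small enough that $n_0\ge3\eps N$.

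By~\eqref{eq:lattice}, the lattice in the statement is $\pi(a(d)y_N)$. Summing first over the last $m$ digits of $\bc$, we see that the left side is bounded by the mean of $|\Phi(y_{N-m})|$, where
$$
\Phi(y)=g^{-m}\sum_{\gamma\in\Gamma_m}\chi_\gamma\,f\big(\pi(a(dt^{-m})u(\gamma)y)\big)
$$
and the $\chi_\gamma$ are constants of modulus one. So it suffices to derive a contradiction from the assumption that $|\Phi(y_{N-m})|>X^{-\eps}$ for a proportion at least $X^{-\eps}$ of all pairs. Discard those pairs for which some $\pi(y_j)$ has a nonzero vector shorter than $g^{-n_0}$. By Lemma~\ref{lem:cusp}, at least $g^{2N-\Delta}$ pairs remain, where $\Delta=2\eps N$. Let $(\bc,\bc')$ be uniform on these.

Starting from $(j,M)=(N-m,m)$, we apply Lemma~\ref{lem:step} repeatedly, to depth $r$. Each pair $(j,M)$ that arises satisfies $j+M\le N$ and $j\ge N-(5/4)^rm\ge0$, and each $n$ is an integer with $n\ge n_0$. At depth $r$ we use the trivial bound $\cD_j(M)\le6M$. If $\cD_j(M)\le sM+O(\Delta)$ for $M=3n,4n,5n$, then the lemma gives $\cD_{j+n}(4n)\le s(1-c_0/4)\,4n+O(\Delta)$. Hence
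\begin{equation}\label{eq:upper}
\cD_{N-m}(m)\le m/4+O(\eps N),
\end{equation}
with an absolute implied constant.

On the other hand, for $z\in K$ we have
$$
\int_{G/\Lambda}f(\pi(u(z)y))\,\overline{f(\pi(y))}\,dy=\langle f\circ u(z_\infty),f_2\rangle,\qquad
f_2(\pi(y))=\int_Uf\big(\pi(u((0,-z_g))ky)\big)\,dk.
$$
Here $\|f_2\|\le1$, because the real and $g$-adic actions commute. Expanding the square and using~\eqref{eq:mix}, we get
$$
\int_{G/\Lambda}|\Phi|^2\ll g^{-2m}\sum_{\gamma,\tilde\gamma\in\Gamma_m}\big(1+g^m|\gamma_\infty-\tilde\gamma_\infty|\big)^{-1/2}\ll g^{-m/2}.
$$
Put $\rho=g^{-m}X^{-3\eps}$. If $h\in G$ is within $\rho$ of the identity, its conjugate by $a(dt^{-m})u(\gamma)$ has real part within $O(X^{-2\eps})$ of the identity and $g$-adic part in $U$. Thus $|\Phi|>\frac12X^{-\eps}$ on the ball of radius $\rho$ about each value of $y_{N-m}$. By injectivity, each such ball has measure $\gg\rho^6$. If we choose one ball for each value of $C_m(y_{N-m})$, they have bounded overlap. So the number of these values is $\ll\rho^{-6}X^{2\eps}g^{-m/2}$, and
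$$
\cD_{N-m}(m)\ge m/2-20\eps N-O(1).
$$
This contradicts~\eqref{eq:upper} when $\eps$ is a sufficiently small absolute constant.
\end{proof}

\section{Exponential Sums over Palindromes}

For $r\ge1$ and $J\ge0$, put
$$
\psi_r(\alpha)=\Big|\frac1r\sum_{a=0}^{r-1}\e(a\alpha)\Big|,\qquad
F_J(\alpha)=\prod_{k=1}^J\psi_g(w_k\alpha),\qquad w_k=g^{J+k}+g^{J-k}.
$$
For $1\le l<N$, a {\it block\/} is the set of palindromes with $2N-1$ digits whose first $l$ digits and middle digit are prescribed, the first digit being prime to $g$. With $J=N-1-l$, it consists of the $g^J$ integers
$$
n_*+g^l\sum_{k=1}^Ja_kw_k,\qquad0\le a_k<g,
$$
for some $n_*$, and it lies in $[X^2/g^2,X^2)$, where $X=g^N$. From now on, $\cA$ denotes the set of elements of a block that are prime to $\kappa$, and
$$
S(\alpha)=\sum_{n\in\cA}\e(n\alpha).
$$
Let $S_0$ be the corresponding sum over the whole block. Detecting the condition $\gcd(n,g^2-1)=1$ by additive characters, we have
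\begin{equation}\label{eq:S}
S(\alpha)=\sum_\beta z_\beta S_0(\alpha+\beta),\qquad|S_0(\alpha)|=g^JF_J(g^l\alpha),
\end{equation}
where $|z_\beta|\le1$ and $\beta$ runs over the multiples of $1/(g^2-1)$ in $[0,1)$.

\begin{lem}\label{lem:majorant}
There is a trigonometric polynomial $T\ge\psi_g$ of degree less than $g$ whose coefficients are nonnegative and sum to $1$, and whose constant term satisfies $1/g\le\widehat T(0)\ll(\log g)/g$, with an absolute implied constant.
\end{lem}

\begin{proof}
Take $T=R^{-1}\sum_{r\le R}\psi_r^2$, where $R=\max\{1,\lfloor c_1g\rfloor\}$ and $c_1\le1/5$ is a small absolute constant. Then $\widehat T(0)=R^{-1}\sum_{r\le R}1/r$. Only the inequality $T(\alpha)\ge\psi_g(\alpha)$ needs proof, and we may assume that $R>1$ and $|\alpha|\le1/2$. If $|\alpha|\le2/g$, then $1-\psi_g(\alpha)\gg(g\alpha)^2$ with an absolute constant, while $1-T(\alpha)\le(\pi R\alpha)^2/3$. If $|\alpha|\ge2/g$, we use the bound $\psi_r(\alpha)\ge2/\pi$ for $r\le1/(2|\alpha|)$ to get
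$$
T(\alpha)\ge\frac4{\pi^2}\min\Big\{1,\frac1{4R|\alpha|}\Big\}\ge\frac1{2g|\alpha|}\ge\psi_g(\alpha).\qedhere
$$
\end{proof}

We define $b$ and $\theta_g$ by
\begin{equation}\label{eq:theta}
b=g^{2\theta_g}=\max\big\{g^{1/2},\ 1/\widehat T(0)\big\}.
\end{equation}
Then $\theta_g\le1/2$, and $\theta_g$ satisfies the lower bound stated in the introduction.

\begin{lem}\label{lem:farey}
For fixed $0<\eps\le1/10$, and all $J\ge0$, $Q\ge1$ and $\beta\in\R$, we have
$$
\sum_{q\le Q}\ \sumh F_J(h/q+\beta)\ll Qe^{-cJ}+Q^2b^{-(1-\eps)J}+g^{\eps J}.
$$
\end{lem}

\begin{proof}
Let $\mathcal I\subset\{1,\ldots,J\}$. If integers $v_k$ with $|v_k|<g$ are not all zero, then $\sum v_kw_k\ne0$, as one sees by reducing modulo $g^{J-k+1}$ for the largest $k$ with $v_k\ne0$. Expanding the product and using the divisor bound, we therefore have
$$
\sum_{q\le Q}\ \sum_{h\bmod q}\ \prod_{k\in\mathcal I}T\big(w_k(h/q+\beta)\big)
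\le\sum_{(v_k)}\ \prod_{k\in\mathcal I}\widehat T(v_k)\sum_{\substack{q\le Q\\q\mid\sum v_kw_k}}q
\ll Q^2\,\widehat T(0)^{\#\mathcal I}+Qe^{o(J)}.
$$
The same bound holds with $T$ replaced by $\psi_g^2$, whose constant term is $1/g$. We may either use $\psi_g\le T$, or split $\mathcal I$ into two halves and apply Cauchy's inequality. This gives
\begin{equation}\label{eq:subproduct}
\sum_{q\le Q}\ \sum_{h\bmod q}\ \prod_{k\in\mathcal I}\psi_g\big(w_k(h/q+\beta)\big)\ll Q^2b^{-\#\mathcal I}+Qe^{o(J)}.
\end{equation}

Split $\{1,\ldots,J\}$ into $s=\lceil1/\eps\rceil$ intervals of at most $\eps J+1$ elements, and let $\eta>0$ be small in terms of $g$ and $\eps$. If $F_J(\alpha)\le e^{-\eta J}$, the product over one of these intervals is at most $e^{-\eta J/s}$. Applying \eqref{eq:subproduct} to the complement of that interval, we see that such points $\alpha=h/q+\beta$ contribute $\ll Q^2b^{-(1-\eps)J}+Qe^{-cJ}$.

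For the other points we follow Col~\cite{Col} in using the identities
$$
gw_{k+1}-w_k=(g^2-1)g^{J+k},\qquad gw_k-w_{k+1}=(g^2-1)g^{J-k-1}.
$$
Since $\psi_g(\alpha)\le\exp(-c\|\alpha\|^2)$, they imply that
\begin{equation}\label{eq:pointwise}
F_J(\alpha)\ll\exp\Big(-c\sum_{i=0}^{2J-1}\|(g^2-1)g^i\alpha\|^2\Big),
\end{equation}
with constants depending only on $g$. If the first two digits of $y\in[0,1)$ differ, then $\|y\|\ge g^{-2}$. So if $F_J(\alpha)>e^{-\eta J}$, the string of the first $2J$ digits of the fractional part of $(g^2-1)\alpha$ changes value only $O(\eta J+1)$ times. For small $\eta$, this confines $\alpha$ modulo $1$ to $O(g^{\eps J})$ intervals of length $g^{-2J}$. Each contains $O(1+Q^2g^{-2J})$ of our points, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:coprime}
For fixed $0<\eps\le1/10$, and uniformly over all blocks and all $Q\ge1$,
$$
\sum_{\substack{1<q\le Q\\\gcd(q,\kappa)=1}}\frac{\tau(q)^2}q\ \sumh|S(h/q)|\ll g^J\big(e^{-c\sqrt J}+Q^{1+\eps}b^{-(1-\eps)J}\big).
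$$
\end{lem}

\begin{proof}
Multiplication by $g$ permutes the residues $h$. By~\eqref{eq:S}, we may therefore divide by $g^J$ and replace $S(h/q)$ by $F_J(h/q+\beta)$, where $(g^2-1)\beta\in\Z$. Consider a dyadic range $R/2<q\le R$.

For $\alpha=h/q+\beta$, each distance in~\eqref{eq:pointwise} is at least $1/q$. So one of any $\lceil\log_gq\rceil+1$ consecutive distances is at least $1/(2g)$, and $F_J(\alpha)\ll\exp(-cJ/\log q)$. This suffices for $R\le\exp(c'\sqrt J)$, if $c'$ is small enough.

If $\exp(c'\sqrt J)<R\le b^{(1-2\eps)J}$, let $J'\le J$ be least with $R\le b^{(1-2\eps)J'}$. We have $F_J(\alpha)\le F_{J'}(g^{J-J'}\alpha)$. Lemma~\ref{lem:farey}, with $J'$ in place of $J$, shows that the range contributes
$$
\ll R^{o(1)}\big(e^{-cJ'}+b^{-\eps J'}+g^{\eps J'}/R\big)\ll R^{-c}.
$$

If $R>b^{(1-2\eps)J}$, the same lemma gives a contribution $\ll R^{o(1)}(e^{-cJ}+Rb^{-(1-\eps)J})$, in which the second term dominates once $R>b^J$. Summing over $R$ completes the proof.
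\end{proof}

\begin{lem}\label{lem:integral}
Let $d$ and $f$ be as in Theorem~\ref{thm:lattices}. For some absolute constant $B$,
$$
\int_0^1S(\alpha)f(L(d\alpha))\,d\alpha\ll(B\log g)^NX^{-\eps_0}\|f\|.
$$
\end{lem}

\begin{proof}
By~\eqref{eq:S}, we may replace $S(\alpha)$ by
$$
S_0(\alpha+\beta)=\e\big(n_*(\alpha+\beta)\big)\prod_{k=1}^JE\big(W_k(\alpha+\beta)\big),
$$
where $E(y)=\sum_{a=0}^{g-1}\e(ay)$ and $W_k=g^{N-1}(g^k+g^{-k})$. The integrand has period $1$, so we may replace $\alpha$ by $\alpha+\xi(\bc+\bc')$ and average over $\bc,\bc'$.

For $i,k\ge1$, the number
$$
W_k(g^{-i}-g^i)/X=g^{k-i-1}-g^{i-k-1}+g^{-k-i-1}-g^{k+i-1}
$$
is within $g^{-1-|i-k|}+g^{-1-k-i}$ of an integer if $i\ne k$, and within $g^{-1-2k}$ of an integer if $i=k$. It vanishes for $i=0$. So there are real linear forms $\ell_k$ on $\Z^N$ with $W_k\xi\equiv\ell_k\pmod1$ and $|\ell_k(\bc+\bc')|\le12/g$.

Put $E^*(y)=\min\{g,1/\|y\|\}$. For $|v|\le24$, the function $v\mapsto E(y+v/g)$ and its first two derivatives are bounded by an absolute multiple of $E^*(y)$. Multiplying by a fixed cutoff and applying Fourier inversion, we obtain
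$$
E(y+z)=\int_\R\rho_y(s)\,\e(sz)\,ds\quad(|z|\le12/g),\qquad\int_\R|\rho_y(s)|\,ds\le B_1E^*(y),
$$
with $B_1\ge1$ absolute. For fixed $\alpha$, this expresses $S_0(\alpha+\beta+\xi(\bc+\bc'))$ as a superposition of characters $\chi(\bc+\bc')$. By Theorem~\ref{thm:lattices}, our integral is
$$
\ll B_1^NX^{-\eps_0}\|f\|\int_0^1\prod_{k=1}^JE^*(W_k\alpha)\,d\alpha.
$$
Replacing $\alpha$ by $\alpha+jg^{J-N}$ fixes the factors with $k<J$ and shifts $W_J\alpha$ by $j/g$ modulo $1$. The mean of $E^*(y+j/g)$ over $j$ modulo $g$ is at most $B_2\log g$, with $B_2$ absolute. By induction, the last integral is at most $(B_2\log g)^J$.
\end{proof}

\section{Distribution of Palindromes}

\begin{thm}\label{thm:BV}
Let $g\ge2$, and let $\theta_g$ be given by~\eqref{eq:theta}. For fixed $\eps>0$,
$$
\sum_{\substack{q\le x^{\theta_g-\eps}\\\gcd(q,\kappa)=1}}\tau(q)^2\max_{y\le x}\max_{a\in\Z}
\left|\#\{n\in\cP^*(y)\,|\,n\equiv a\bmod q\}-\frac{\#\cP^*(y)}q\right|\ll x^{1/2}e^{-c\sqrt{\log x}}.
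$$
The same bound holds with $\cP^*(y)$ replaced by any one of the sets $\cA$ contained in $[1,x]$.
\end{thm}

\begin{proof}
For a set $\cA$, the difference is at most $q^{-1}\sum_{0<h<q}|S(h/q)|$ in absolute value. Reducing the fractions to lowest terms costs a factor $\sum_{m\le x}\tau(m)^2/m\ll(\log x)^4$. We then apply Lemma~\ref{lem:coprime} with $\min\{\eps/2,1/10\}$ in place of $\eps$. Since $b\le g$ and $g^J\le x^{1/2}$, the stated bound follows.

Apart from one-digit numbers, $\cP^*(y)$ is a disjoint union of sets $\cA$, with $O(1)$ of them for each pair $(J,l)$. The majorant for $|S|$ given by~\eqref{eq:S}, which is all that the proof of Lemma~\ref{lem:coprime} uses, depends only on $(J,l)$. Summing over the $O((\log x)^2)$ possible pairs gives the first assertion.
\end{proof}

We now turn to moduli near the square root. Write $\cA_q=\{n\in\cA\,|\,q\text{ divides }n\}$.

\begin{thm}\label{thm:middle}
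There are absolute constants $0<\eps_1<1/10$ and $g_1$ such that the following holds for $g\ge g_1$. Fix $l$ and a smooth function $w$ supported in $[1/2,4]$. Then
$$
\sum_{\substack{d\le X^{\eps_1}\\\gcd(d,\kappa)=1}}\tau(d)\sup_Q
\left|\sum_{q\equiv0\bmod d}w(q/Q)\,\#\cA_q-\frac{\varphi(\kappa)}\kappa\cdot\frac{\#\cA}d\int_0^\infty w(v)\frac{dv}v\right|\ll Xe^{-c\sqrt N},
$$
where the supremum is over $X^{1-\eps_1}\le Q\le X^{1+\eps_1}$.
\end{thm}

\begin{proof}
We take $g_1$ so large that $b\ge g^{1-\eps_1/3}$, and we may assume that $N$ is large. As $\cA_q$ is empty unless $\gcd(q,\kappa)=1$, the sum over $q$ equals
$$
\sum_{d_0\mid\kappa}\mu(d_0)\sum_{m\ge1}\frac{w(d'm/Q)}{d'm}\sum_{h\bmod d'm}S\Big(\frac h{d'm}\Big),\qquad d'=dd_0.
$$
Let $r=\gcd(h,m)$, and let $q'$ be the reduced denominator of $h/(d'm)$, so that $m/r\le q'\le4Q/r$. If $r\le X^{2\eps_1}$, then $q'\gg X^{1-4\eps_1}$. The terms therefore fall into three disjoint classes:
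$$
\text{(i) }q'\le X^{1/2};\qquad\text{(ii) }q'>X^{1/2},\ r>X^{2\eps_1};\qquad\text{(iii) }r\le X^{2\eps_1}.
$$
A given fraction with reduced denominator $q'$ occurs with total absolute weight $O(1/{\rm lcm}(d,q'))$, uniformly in $Q$, and
\begin{equation}\label{eq:lcm}
\sum_{d\le X}\frac{\tau(d)}{{\rm lcm}(d,q')}\ll\frac{N^2\tau(q')^2}{q'}.
\end{equation}

Condition (i) depends only on the fraction, so in this class we can sum over $d_0$ and restore the condition $\gcd(q,\kappa)=1$. The terms with $q'=1$ give the main term, with an error $O(X/Q)$ for each $d$. The other terms contribute $O(Xe^{-c\sqrt N})$ in total, by \eqref{eq:lcm} and Lemma~\ref{lem:coprime}.

In class (ii) we have $X^{1/2}<q'\le4X^{1-\eps_1}$. Multiplication by $g^l$ is $g^l$-to-one modulo $1$ and does not increase denominators. So by \eqref{eq:S}, \eqref{eq:lcm} and Lemma~\ref{lem:farey} with $\eps=\eps_1/3$, the terms with $q'\asymp R$ contribute
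$$
\ll X^{1+o(1)}\big(e^{-cJ}+Rb^{-(1-\eps)J}+g^{\eps J}/R\big)\ll X^{1-c}.
$$

For class (iii), fix a Schwartz function $k$ such that $\int k(y)\e(sy)\,dy$ equals $1$ for $g^{-2}\le s\le1$ and vanishes at $s=0$. Then
$$
S(\beta)=X^2\int_\R k\big(X^2(\alpha-\beta)\big)S(\alpha)\,d\alpha.
$$
Fix $d$, $d_0$ and $r$, and write $m=rm_1$, $h=rh_1$. As $(h_1,m_1)$ runs over coprime pairs with $m_1\ge1$, the point $(y,v)=(X(m_1d'\alpha-h_1),m_1/X)$ runs over the primitive vectors of $L(d'\alpha)$ with $v>0$. Unfolding the sum over $h$, we find that these terms contribute
$$
\mu(d_0)\,X\int_0^1S(\alpha)f(L(d'\alpha))\,d\alpha,
$$
where $f(L)$ is the sum, over the primitive vectors of $L$, of the function
$$
\Psi(y,v)=\frac{w(d'rXv/Q)}{d'rv}\,k\Big(\frac y{d'v}\Big).
$$
Since $\int\Psi\,dy=0$, Siegel's mean value theorem for primitive vectors~\cite{Si} shows that $f$ has mean zero. The function $\Psi$ and its derivatives up to order $3$ are $\ll X^{B'\eps_1}(1+|y|+|v|)^{-6}$, with $B'$ absolute. A unimodular lattice has $O(1+R^2)$ primitive vectors of length at most $R$, so $\|f\|\ll X^{B'\eps_1}$. Also $g/d'\in\Z_g$, because $d_0$ is square-free. By Lemma~\ref{lem:integral}, class (iii) contributes in total
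$$
\ll X^{1-\eps_0+(B'+4)\eps_1}(B\log g)^N.
$$
We choose $\eps_1\le\eps_0/(2B'+8)$, and then $g_1$ so large that also $B\log g\le g^{\eps_0/4}$ for $g\ge g_1$. The last bound is then $O(X^{1-\eps_0/4})$.
\end{proof}

\begin{cor}\label{cor:rough}
Let $g\ge g_1$, fix $l$, and let $X^{1-\eps_1/2}\le Q\le X^{1+\eps_1/2}$. The number of $n\in\cA$ that have a divisor in $[Q,2Q]$ and no prime factor below $X^{1/4}$ is at most
$$
B_0\,\frac\kappa{\varphi(\kappa)}\cdot\frac{\#\cA}{(\log X)^2}+O\big(Xe^{-c\sqrt N}\big),
$$
where $B_0$ is an absolute constant.
\end{cor}

\begin{proof}
Let $\lambda^+_d$ be the upper bound weights of the linear sieve of level $X^{\eps_1/2}$, for the primes below $X^{\eps_1/6}$ that do not divide $\kappa$; see \cite[Chapter~12]{FI}. Then $\lambda_1^+=1$, $|\lambda^+_d|\le1$, and $\sum_{d\mid m}\lambda^+_d\ge0$ for all $m$. For large $X$, the nonnegative sum $\sum_d\lambda^+_d/d$ is at most an absolute multiple of $\kappa/(\varphi(\kappa)\log X)$. Fix $w\ge0$ with $w\ge1$ on $[1,2]$. Sifting both the divisor $q$ and its cofactor, we see that the number in question is at most
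$$
\sum_{d_1,d_2}\lambda^+_{d_1}\lambda^+_{d_2}\sum_{q\equiv0\bmod d_1}w(q/Q)\,\#\cA_{qd_2}.
$$
Now apply Theorem~\ref{thm:middle} with $d=d_1d_2$, and with $Qd_2$ in place of $Q$.
\end{proof}

To pass from blocks to $\cP^*(x)$, we use the following {\it covering\/}. Fix $l$. There are $O(x^{1/2-1/(2l)})$ palindromes up to $x^{1-1/l}$. The other elements of $\cP^*(x)$ are covered by disjoint sets $\cA$ with this value of $l$. Each of these has $x^{1-1/l}\le X^2\ll x$, and the sum of their parameters $X$ is $O_l(x^{1/2})$. At most $g$ of them are not contained in $[1,x]$, and these have $O_g(g^{-l}x^{1/2})$ elements in all. As $\#\cP^*(x)\gg x^{1/2}$, these discrepancies become negligible if we let $x\to\infty$ and then $l\to\infty$.

\begin{cor}\label{cor:tau}
If $g\ge g_1$, then as $x\to\infty$,
$$
\sum_{n\in\cP^*(x)}\tau(n)\sim\frac{\varphi(\kappa)}\kappa\,\#\cP^*(x)\log x.
$$
\end{cor}

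\begin{proof}
Fix $l$. The sum of $\tau(n)$ over $\cA$ lies between $2\sum_{q<X/g}\#\cA_q$ and $2\sum_{q\le X}\#\cA_q$. We bound these from below and from above with a smooth dyadic partition of unity. We use Theorem~\ref{thm:BV} for the ranges below $X^{1-\eps_1/2}$, and Theorem~\ref{thm:middle} with $d=1$ for the others. Both bounds equal $2(\varphi(\kappa)/\kappa)\,\#\cA\log X+O(X)$. The covering gives the result.
\end{proof}

\section{Prime Palindromes}

\begin{thm}\label{thm:main}
For every $g\ge2$, we have as $x\to\infty$
$$
\#\{n\in\cP(x)\,|\,n\text{\rm\ is prime}\}\le\big(C_g+o(1)\big)\,\frac\kappa{\varphi(\kappa)}\cdot\frac{\#\cP^*(x)}{\log x},
$$
where $C_g\le2/\theta_g\le8$. Moreover, there are absolute constants $\delta>0$ and $g_0$ such that $C_g\le4-\delta$ for all $g\ge g_0$.
\end{thm}

\begin{proof}
Fix $l$ and $0<\theta<\theta_g$, and consider a set $\cA$ with $X\to\infty$. Put
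$$
D=X^{2\theta},\qquad Y=\frac\kappa{\varphi(\kappa)}\cdot\frac{\#\cA}{\log D}.
$$
By the covering above, if every such $\cA$ contains at most $\rho Y+o(X/\log X)$ primes, then $C_g\le\rho/\theta$. In the counting estimates below, we omit error terms of size $o(X/\log X)$. By Theorem~\ref{thm:BV}, this includes all sieve remainders with moduli up to $D$.

Consider Selberg's weight
$$
\varpi(n)=\sum_{\substack{d\mid n\\d<\sqrt D}}\lambda_d,\qquad\lambda_d=\mu(d)\Big(1-\frac{2\log d}{\log D}\Big).
$$
The standard evaluation of Selberg's quadratic form shows that the sum of $\lambda_{d_1}\lambda_{d_2}/{\rm lcm}(d_1,d_2)$ over $d_1,d_2<\sqrt D$ prime to $\kappa$ is asymptotic to $\kappa/(\varphi(\kappa)\log\sqrt D)$. Hence
\begin{equation}\label{eq:selberg}
\sum_{n\in\cA}\varpi(n)^2=2Y.
\end{equation}
Every prime in $\cA$ has $\varpi(n)=1$, so we may take $\rho=2$. Letting $\theta\to\theta_g$ gives the first assertion.

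For the second, we show that composite numbers make a definite contribution to~\eqref{eq:selberg}. Let $\mathcal S(\cA_q,z)$ be the number of elements of $\cA_q$ with no prime factor below $z$. Let $q=D^v\le D^{4/5}$ be a product of one or two distinct primes, each at least $z\ge D^{1/4}$, and write $D/q=z^s$. The linear sieve \cite[Chapter~12]{FI} and Mertens' formula give, apart from remainder terms,
$$
\mathcal S(\cA_q,z)\le\frac{(2+o(1))Y}{q(1-v)}\quad(s\le3),\qquad
\mathcal S(\cA_q,z)\ge\frac{(2\log(s-1)+o(1))Y}{q(1-v)}\quad(2\le s\le4).
$$
The remainders involve moduli $qd\le D$, where $d$ is composed of primes below $z$. When we sum over $q$, each such modulus occurs $O(1)$ times.

Let $\cR$ be the set of $n\in\cA$ whose least prime factor is $p_1=D^{\alpha_1}$ with $0.26\le\alpha_1\le0.27$. These $n$ are composite. Let $\nu(n)$ be the number of distinct primes $p\mid n$ with $p_1<p<\sqrt D$. Then
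$$
\#\cR=\sum_{p_1}\mathcal S(\cA_{p_1},p_1)\ge2Y\int_{0.26}^{0.27}\log\Big(\frac{1-2\alpha}\alpha\Big)\frac{d\alpha}{\alpha(1-\alpha)},
$$
and
\begin{align*}
\sum_{n\in\cR}\nu(n)=\sum_{p_1,p}\mathcal S(\cA_{p_1p},p_1)
&\le2Y\int_{0.26}^{0.27}\int_\alpha^{1/2}\frac{d\beta\,d\alpha}{\alpha\beta(1-\alpha-\beta)}\\
&=2Y\int_{0.26}^{0.27}\log\Big(\frac1\alpha\Big)\frac{d\alpha}{\alpha(1-\alpha)}.
\end{align*}
On this interval, $\log(1-2\alpha)+\frac23\log(1/\alpha)>0.09$ and $\alpha(1-\alpha)<1/5$. Therefore
\begin{equation}\label{eq:few}
\#\{n\in\cR\,|\,\nu(n)\le2\}\ge\#\cR-\frac13\sum_{n\in\cR}\nu(n)\ge0.009\,Y.
\end{equation}

Let $n$ be counted in~\eqref{eq:few}, and let $D^{\alpha_1}<D^{\alpha_2}<\cdots$ be its prime factors below $\sqrt D$. The product of any two of them exceeds $\sqrt D$, so $\varpi(n)=1-\sum_i(1-2\alpha_i)$. That is,
$$
\varpi(n)=\begin{cases}
2\alpha_1\ge0.52&\text{if }\nu(n)=0,\\
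2(\alpha_1+\alpha_2)-1\ge0.04&\text{if }\nu(n)=1,\\
2(\alpha_1+\alpha_2+\alpha_3-1)&\text{if }\nu(n)=2.
\end{cases}
$$
Define the absolute constant
$$
\eta=\min\Big\{\frac1{50},\ \frac{\eps_1}4,\ \frac1{1250B_0}\Big\}.
$$
Suppose that $g\ge g_1$ is so large that we can take $2\theta\ge1-\eta$. If $|\varpi(n)|<2\eta$, then $\nu(n)=2$ and $|\alpha_1+\alpha_2+\alpha_3-1|<\eta$. Such an $n$ has a divisor in $[X^{1-2\eta},X^{1+\eta}]$ and no prime factor below $X^{1/4}$. This interval is covered by at most $5\eta\log X$ dyadic intervals. By Corollary~\ref{cor:rough}, the number of such $n$ is at most $5\eta B_0Y\le0.004\,Y$.

Hence at least $0.005\,Y$ composite elements of $\cA$ satisfy $\varpi(n)^2\ge4\eta^2$. By~\eqref{eq:selberg}, we may take $\rho=2-\eta^2/50$, and so
$$
C_g\le\frac{2-\eta^2/50}{\theta_g}.
$$
The right side tends to $4-\eta^2/25$ as $g\to\infty$. The theorem follows with $\delta=\eta^2/50$.
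\end{proof}

\section{Remarks and Open Problems}

Theorem~\ref{thm:lattices} holds in every base, with the same exponent. A large base is needed only to absorb the factor $(B\log g)^N$ in Lemma~\ref{lem:integral} and the similar loss in Lemma~\ref{lem:majorant}. Both losses come from taking absolute values of exponential sums. We expect that the level $1/2$ and Theorem~\ref{thm:middle} hold for every $g\ge2$, but we have not been able to prove either. A proof would seem to require cancellation in the sum of $S(h/q)$ over $h$.

We made no attempt to optimize $\delta$, and the value given by our argument is very small. It would be of interest to reach a constant such as $3.9$, or to treat the base $g=10$. The expected value is $C_g=1$, but there is still no base in which infinitely many prime palindromes are known to exist.

\end{document}
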